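\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{Sparse random graphs and Galton--Watson trees:\\ absolute continuity without smooth noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
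We study continued fractions that branch along a Galton--Watson tree. We show that the limiting eigenvalue distribution of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$ has an absolutely continuous part if and only if $c>1$, and that the density of this part is then positive almost everywhere on $\RR$. Bordenave, Sen and Vir\'ag \cite{BSV} had obtained a continuous part for $c>1$, and Arras and Bordenave \cite{AB} an absolutely continuous part for large $c$. We also show that the effective conductance of a supercritical Galton--Watson tree, conditioned on survival, has a density unless the tree is deterministic. This answers a question of Lyons, Pemantle and Peres \cite{LPP}. The proofs combine a restriction to typical particles, as in Geldbach's work on hyperbolic branching Brownian motion \cite{Gel}, with Li's Fourier decay for stationary measures \cite{Li}.
\end{abstract}

\section{Introduction}

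Many quantities attached to a random tree can be computed from their values on the subtrees of the root, so that their laws solve a fixed point equation. If the equation contains a random variable with a density, the solution usually inherits one. If the only randomness is the shape of the tree, then any smoothness has to be created by the recursion itself. Without branching this can fail, as there are random continued fractions with singular laws. In this paper we show that it cannot fail for continued fractions that branch, and we apply this to two problems.

The first problem concerns the Erd\H{o}s--R\'enyi graph $G(n,c/n)$. The empirical distribution of the eigenvalues of its adjacency matrix converges to a deterministic measure $\sigma_c$, see for example \cite{BL}. This measure has a dense set of atoms for every $c$ \cite{Sal}, and it is purely atomic for $c\leq1$. Bordenave, Sen and Vir\'ag \cite{BSV} proved that it has a continuous part as soon as $c>1$. They did so by bounding the mass of the atoms, which leaves open whether the continuous part is singular. Coste and Salez \cite{CS} identified $c=e$ as the threshold for extended states at the single energy $0$. Arras and Bordenave \cite{AB} proved that the limiting tree has absolutely continuous spectrum when $c$ is large, and hence that $\sigma_c$ has an absolutely continuous part for such $c$. Their argument needs the degrees to be concentrated. To our knowledge, the existence of an absolutely continuous part has remained open in the rest of the supercritical phase.

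The second problem concerns the effective conductance from the root of a Galton--Watson tree to infinity. Lyons, Pemantle and Peres \cite{LPP} computed its distribution numerically and asked whether it is absolutely continuous. The question led Lyons \cite{Lyo00} to study related continued fractions without branching, some of which he showed to be singular. Simon, Solomyak and Urba\'nski \cite{SSU} then proved absolute continuity in that model for almost every parameter in an interval. For linear recursions on trees, absolute continuity is well understood, see \cite{Liu}. There the Fourier transform satisfies a simple functional equation, which is not the case in our two problems.

\subsection{The model}

Let $T$ be a Galton--Watson tree whose offspring variable $Z$ has mean $m\in(1,\infty]$. We say that $T$ survives if it is infinite, and we write $q>0$ for the probability of this event.

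For the spectral problem we assume $m<\infty$, and we allow the root to have its own offspring law. Thus $T^o$ is a tree whose root $o$ has $Z_o$ children, where $\PP(Z_o\geq1)>0$, and each child starts an independent copy of $T$. The vertices carry independent copies $V_x$ of a bounded real random variable $V$, independent of the tree. The operator
\[
 (H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x)
\]
is almost surely essentially self-adjoint on the finitely supported functions, and so are its restrictions to the subtrees of descendants \cite{BLS}. Let $\HH$ be the upper half plane. The \emph{density of states} is the probability measure $\sigma$ on $\RR$ given by
\[
 \int\frac{\sigma(dE)}{E-z}=\EE[G(z)],\qquad G(z)=\langle\delta_o,(H-z)^{-1}\delta_o\rangle,\qquad z\in\HH.
\]
If $V=0$ and both $Z$ and $Z_o$ are Poisson with mean $c$, then $\sigma=\sigma_c$ \cite{BL}. If $Z=k$ and $Z_o=k+1$, then $H$ is the Anderson model on a regular tree.

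Define $\Gamma(z)$ like $G(z)$, with $T$ in place of $T^o$, and let $J(z)=-1/z$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
 \Gamma(z)=J\Big(z-V+\sum_{i=1}^{Z}\Gamma_i(z)\Big),\qquad
 G(z)=J(S(z)),\qquad S(z)=z-V_o+\sum_{i=1}^{Z_o}\Gamma_i(z).
\end{equation}
In each sum the $\Gamma_i$ belong to the subtrees of the children of the root, and are independent copies of $\Gamma$.

For the second problem we fix $\lambda>0$ and give conductance $\lambda^{-n}$ to the edges of $T$ between generations $n$ and $n+1$. Let $C_\lambda$ be the effective conductance from the root to infinity. The case $\lambda=1$ corresponds to simple random walk. If $\lambda<m$, then $C_\lambda>0$ almost surely on survival \cite{Lyo90}. By the series and parallel laws,
\begin{equation}\label{eq:cond}
 C_\lambda=\sum_{i=1}^{Z}\frac{C_{\lambda,i}}{\lambda+C_{\lambda,i}}.
\end{equation}

Both recursions will be reduced to a single equation on the boundary $\partial\HH=\RR\cup\{\infty\}$. Let $(U,N)$ be any random element of $\RR\times\{1,2,\dots\}$ such that
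\begin{equation}\label{eq:branch}
 \PP(N\geq2)>0.
\end{equation}
Given a probability measure $\mu$ on $\RR$, let $X_1,X_2,\dots$ be independent with law $\mu$, and independent of $(U,N)$. We call $\mu$ a \emph{solution} if $U+X_1+\dots+X_N\neq0$ almost surely and
\begin{equation}\label{eq:rde}
 X:=J\Big(U+\sum_{i=1}^N X_i\Big)\quad\text{has law }\mu.
\end{equation}

\subsection{Results}

Our first result shows that an absolutely continuous part appears together with the giant component. Let
\[
 \Sigma=\bigcup_{v\in\supp V}\ \bigcup_{k\geq1:\ \PP(Z=k)>0}\big(v-2\sqrt k,\ v+2\sqrt k\big).
\]

\begin{thm}\label{thm:spectrum}\leavevmode
\begin{enumerate}[label=(\roman*)]
 \item The measure $\sigma_c$ has a non-zero absolutely continuous part if and only if $c>1$. For $c>1$, the density of this part is positive at Lebesgue almost every point of $\RR$.
 \item More generally, if $1<m<\infty$, then the absolutely continuous part of $\sigma$ has a positive density at almost every point of $\Sigma$.
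\end{enumerate}
\end{thm}

Part (ii) includes the Anderson model on a regular tree of degree at least three, with a Bernoulli potential of any strength. In that case $\Sigma$ is the whole spectrum up to finitely many points. The model on $\ZZ$ behaves differently, as its density of states is singular at large coupling \cite{MM}. Note that Theorem \ref{thm:spectrum} concerns the averaged spectral measure and makes no claim about delocalisation. It also does not rule out an additional singular continuous part.

The second result answers the question of Lyons, Pemantle and Peres for every offspring law.

\begin{thm}\label{thm:cond}
Assume that $1<m\leq\infty$ and that $Z$ is not constant. Conditionally on survival, the following statements hold.
\begin{enumerate}[label=(\roman*)]
 \item For every $0<\lambda<m$, the law of $C_\lambda$ is absolutely continuous.
 \item The escape probability $\gamma=C_1/(1+C_1)$ has a $C^\infty$ density on $\RR$ if and only if all moments of $Z$ are finite. In that case $C_1$ has a $C^\infty$ density as well.
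\end{enumerate}
\end{thm}

Both theorems rest on the following dichotomy, which needs no assumption on moments.

\begin{thm}\label{thm:rde}
Every solution of \eqref{eq:rde} either is a point mass or has a lower semicontinuous density with values in $[0,\infty]$.
\end{thm}

Our starting point is an idea of Geldbach \cite{Gel}, who studies the measure on $\partial\HH$ generated by hyperbolic branching Brownian motion. He keeps only the typical particles, defined through a cut-off along their whole trajectory. These carry most of the mass and satisfy stronger estimates than the full population, and regularity is then transferred from them to the full measure. We follow this plan, calling a particle typical if it has a distinguished line of descent along which all hyperbolic steps are bounded. The estimates in \cite{Gel} are moment bounds that use the Brownian noise, and we need a substitute. We choose the line of descent so that the typical part of $\mu$ is exactly the stationary measure of a random walk on $\SL$. A theorem of Li \cite{Li} then gives it a small power of Fourier decay.

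Such decay is far too weak to give a density directly. However, because of the branching, $\mu$ is a convolution factor of a part of its own step distribution. Each typical sibling along a line of descent therefore adds a fixed fraction of a derivative, and finitely many of them produce a continuous density. The principle that Fourier decay of the potential makes a transfer operator smoothing is known from the Anderson model on $\ZZ$, see \cite{CK,ST}. There the decay is a hypothesis, whereas here the tree supplies it.

In Section \ref{sec:typical} we construct the typical part of $\mu$ and bound its Fourier transform. In Section \ref{sec:density} we deduce Theorem \ref{thm:rde} and Theorem \ref{thm:cond} (i). In Section \ref{sec:more} we prove a lower bound on $\mu$, which leads to Theorem \ref{thm:spectrum}, and we prove Theorem \ref{thm:cond} (ii). Section \ref{sec:open} contains some open questions.

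\section{Typical particles}\label{sec:typical}

In this section $\mu$ is a solution which is not a point mass. We think of $X$ in \eqref{eq:rde} as the position of a particle and of $X_1,\dots,X_N$ as the positions of its children. Set
\[
 W_i=U+\sum_{j\leq N,\ j\neq i}X_j,\qquad g_w=\begin{pmatrix}0&-1\\1&w\end{pmatrix}\in\SL.
\]
The matrix $g_w$ acts as the hyperbolic isometry $z\mapsto J(w+z)$, so $X=g_{W_i}X_i$ for each $i\leq N$. Observe that $X_i$ is independent of $(N,W_i,(X_j)_{j\neq i})$. In particular, if $\nu$ is the law of $W_1$, then
\begin{equation}\label{eq:stat}
 \mu=J_*(\nu*\mu),
\end{equation}
where $J_*$ denotes the push-forward. For a finite measure $\alpha$ we write $\widehat\alpha(\xi)=\int e^{i\xi x}\alpha(dx)$. This section is devoted to the following estimate.

\begin{prop}\label{prop:typical}
For every $\delta\in(0,1)$ there are $K,\eps>0$ and a measure $\mu^K\leq\mu$ of mass at least $1-\delta$ such that, for every $\chi\in C_c^\infty(\RR)$,
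\[
 \big|\widehat{\chi\mu^K}(\xi)\big|\leq C_\chi(1+|\xi|)^{-\eps},\qquad\xi\in\RR.
\]
\end{prop}

We construct $\mu^K$ in Lemma \ref{lem:fixed} and obtain the decay from Lemma \ref{lem:decay}. First we exclude atoms, by the standard argument with atoms of maximal mass.

\begin{lem}\label{lem:atoms}
The measure $\mu$ has no atoms.
\end{lem}

\begin{proof}
Suppose otherwise. Let $p>0$ be the largest mass of an atom and let $A$ be the finite set of atoms of mass $p$. Note that $0\notin A$. Since $J$ is an involution, we have for $a\in A$ that
\[
 p=\PP\big(W_1+X_1=J(a)\big)=\EE\big[\mu(\{J(a)-W_1\})\big].
\]
The integrand is at most $p$, so $J(a)-W_1\in A$ almost surely. The sets $J(A)-W_1$ and $A$ have the same cardinality, and are therefore equal. Hence $W_1=\max J(A)-\max A$ almost surely. But on the event $\{N\geq2\}$, which has positive probability, $W_1$ is the sum of $X_2$ and an independent variable. It cannot be constant, because $X_2$ is not.
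\end{proof}

Fix $K>0$. We would like to call a particle \emph{typical} if it has a typical child, and if its first typical child $i$ satisfies $|W_i|\leq K$. This definition refers to itself, so we make it precise through a fixed point. Suppose that a child at position $x$ is typical with probability $h(x)$, independently of the other children. Given $U$, $N$ and the positions, the parent is then typical with probability
\begin{equation}\label{eq:M}
 M_h=\sum_{i=1}^N\II_{\{|W_i|\leq K\}}\,h(X_i)\prod_{j<i}\big(1-h(X_j)\big)\in[0,1].
\end{equation}
We define $\Phi h(x)=\EE[M_h\mid X=x]$. Because $X$ has law $\mu$, this means that for every bounded measurable $\psi$,
\begin{equation}\label{eq:Phi}
 \int\psi\,\Phi h\,d\mu=\EE[\psi(X)M_h].
\end{equation}
The typical part of $\mu$ will be $h\mu$ for a fixed point $h$ of $\Phi$.

\begin{lem}\label{lem:fixed}
For every $\delta\in(0,1)$ there are $K>0$, a measure $\mu^K\leq\mu$ of mass at least $1-\delta$, and a probability measure $\theta$ on $[-K,K]$ which is not a point mass, such that
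\[
 \mu^K=J_*(\theta*\mu^K).
\]
\end{lem}

\begin{proof}
Let $b_K=\PP(\max_{i\leq N}|W_i|>K)$, which tends to $0$ as $K\to\infty$. By \eqref{eq:branch} and $N\geq1$ we have $0<\delta-\EE[\delta^N]<\PP(N\geq2)$. We fix $K$ such that
\begin{equation}\label{eq:K}
 b_K\leq\delta-\EE[\delta^N].
\end{equation}
Consider the set
\[
 \mathcal D=\Big\{h\in L^2(\mu):\ 0\leq h\leq1,\ \int h\,d\mu\geq1-\delta\Big\}.
\]
It is non-empty and convex, and it is compact and metrisable in the weak topology.

We first check that $\Phi$ maps $\mathcal D$ to itself. Clearly $0\leq\Phi h\leq1$. Without the indicators, the sum in \eqref{eq:M} telescopes to $1-\prod_{j\leq N}(1-h(X_j))$. Therefore, by \eqref{eq:K},
\[
 \int\Phi h\,d\mu=\EE[M_h]\geq1-\EE\Big[\Big(1-\int h\,d\mu\Big)^N\Big]-b_K\geq1-\EE[\delta^N]-b_K\geq1-\delta.
\]

Next we check that $\Phi$ is weakly continuous. Let $h_n\to h$ weakly in $\mathcal D$ and let $\psi$ be bounded. For fixed $i$, the functions $h_n(x_i)\prod_{j<i}(1-h_n(x_j))$ converge weakly in $L^2(\mu^{\otimes i})$ to the same expression with $h$. Indeed, they are uniformly bounded, and they converge when tested against products of functions of one variable. The contribution of the index $i$ to $\EE[\psi(X)M_{h_n}]$ is the integral of this function against
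\[
 \EE\big[\psi(X)\II_{\{i\leq N,\ |W_i|\leq K\}}\ \big|\ X_1=x_1,\dots,X_i=x_i\big],
\]
which is bounded and does not depend on $n$. So each contribution converges. The indices $i>L$ contribute at most $\|\psi\|_\infty\PP(N>L)$ in total, uniformly in $n$. By \eqref{eq:Phi}, and since bounded functions are dense in $L^2(\mu)$, we get $\Phi h_n\to\Phi h$ weakly.

The Schauder--Tychonoff theorem now gives $h\in\mathcal D$ with $\Phi h=h$. We set $\mu^K=h\mu$ and
\[
 \theta(B)=\sum_{i\geq1}\EE\Big[\II_{\{i\leq N,\ W_i\in B\cap[-K,K]\}}\prod_{j<i}\big(1-h(X_j)\big)\Big].
\]
In the $i$-th term of $\EE[\psi(X)M_h]$ we write $X=J(W_i+X_i)$ and use the independence of $X_i$ from the remaining variables. This gives
\[
 \int\psi\,d\mu^K=\EE[\psi(X)M_h]=\iint\psi\big(J(w+x)\big)\,\mu^K(dx)\,\theta(dw),
\]
which is the required identity. Taking $\psi=1$ shows that $\theta$ has mass one.

Finally, the term $i=1$ shows that $\theta$ dominates the measure $\PP(N\geq2,\ |W_1|\leq K,\ W_1\in\cdot\,)$. This measure is non-zero because $b_K<\PP(N\geq2)$. It has no atoms, by Lemma \ref{lem:atoms} applied to $X_2$. Hence $\theta$ is not a point mass.
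\end{proof}

We now recall Li's theorem \cite{Li}, which builds on work of Bourgain and Dyatlov \cite{BD}. We need it for $\SL$, in the form for oscillatory integrals, with a fixed phase and amplitude. Here $\partial\HH$ is viewed as the projective line, a smooth circle.

\begin{thm}[Li]\label{thm:Li}
Let $\Theta$ be a Borel probability measure on $\SL$ whose support generates a Zariski dense subgroup, and assume that $\int\|g\|^s\,\Theta(dg)<\infty$ for some $s>0$. Let $\alpha$ be the unique probability measure on $\partial\HH$ with $\alpha=\int g_*\alpha\,\Theta(dg)$. Then there is $\eps>0$ such that, for all $\chi\in C^1(\partial\HH)$ and all real $\varphi\in C^2(\partial\HH)$ with $\varphi'\neq0$ on $\supp\chi$,
\[
 \int e^{i\xi\varphi}\chi\,d\alpha=O(|\xi|^{-\eps})\qquad\text{as }|\xi|\to\infty.
\]
\end{thm}

\begin{lem}\label{lem:decay}
Let $\theta$ be a probability measure on $\RR$ which has a finite first moment and is not a point mass. Let $\alpha$ be a non-zero finite measure on $\RR$, without atoms, such that $\alpha=J_*(\theta*\alpha)$. Then there is $\eps>0$ such that $|\widehat{\chi\alpha}(\xi)|\leq C_\chi(1+|\xi|)^{-\eps}$ for every $\chi\in C_c^\infty(\RR)$.
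\end{lem}

\begin{proof}
Let $\Theta$ be the image of $\theta$ under $w\mapsto g_w$. After normalisation, $\alpha$ is the stationary measure of $\Theta$. The moment condition holds because $\|g_w\|\leq1+|w|$. If $w\neq w'$ belong to $\supp\theta$, then
\[
 g_w^{-1}g_{w'}=\begin{pmatrix}1&w'-w\\0&1\end{pmatrix},\qquad
 g_{w'}g_w^{-1}=\begin{pmatrix}1&0\\w-w'&1\end{pmatrix}.
\]
The Zariski closure of the group generated by $\supp\Theta$ thus contains the upper and lower unipotent subgroups, and these generate $\SL$. We conclude by Theorem \ref{thm:Li}, with a smooth $\varphi$ such that $\varphi(x)=x$ near $\supp\chi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
Take $\mu^K$ and $\theta$ from Lemma \ref{lem:fixed}. The measure $\mu^K$ has no atoms by Lemma \ref{lem:atoms}, and $\theta$ has compact support. So Lemma \ref{lem:decay} applies.
\end{proof}

\section{From typical particles to a density}\label{sec:density}

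We keep the assumptions of the previous section. For a finite measure $\alpha$ on $\RR$ without atoms, let
\[
 \mathcal T\alpha=J_*(\nu*\alpha).
\]
This is well defined because $\nu*\alpha$ does not charge $0$. The map $\mathcal T$ is linear, monotone and mass preserving, and $\mathcal T\mu=\mu$ by \eqref{eq:stat}.

Let $H^s$ be the Sobolev space on $\RR$ with squared norm $\int|\widehat f(\xi)|^2(1+\xi^2)^s\,d\xi$. We use three standard facts. Every finite measure belongs to $H^{-1}$. Every element of $H^1$ is a continuous function. Lastly, if $\chi\in C_c^\infty(\RR\setminus\{0\})$, then $\alpha\mapsto J_*(\chi\alpha)$ maps $H^s$ to itself for every $s\in\RR$, since Sobolev spaces are locally invariant under smooth multipliers and diffeomorphisms.

\begin{prop}\label{prop:piece}
Let $\alpha\leq\mu$ be a non-zero measure with $\mathcal T\alpha=\alpha$. Then $\alpha$ dominates a non-zero measure with a continuous density.
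\end{prop}

\begin{proof}
We isolate the steps in which the second child is typical. Take $\mu^K$ and $\eps$ from Proposition \ref{prop:typical} with $\delta=1/2$, and choose $\chi\in C_c^\infty(\RR)$ with $0\leq\chi\leq1$ and $\chi\mu^K\neq0$. Let
\[
 \tau=\PP\Big(N\geq2,\ U+\sum_{j=3}^NX_j\in\cdot\,\Big),\qquad\nu_0=\tau*(\chi\mu^K).
\]
Then $\nu_0$ is non-zero and $\nu_0\leq\tau*\mu\leq\nu$. Moreover $|\widehat{\nu_0}(\xi)|\leq C(1+|\xi|)^{-\eps}$, so convolution with $\nu_0$ maps $H^s$ to $H^{s+\eps}$ for every $s$.

Starting from $\alpha_0=\alpha$, we construct non-zero measures $\alpha_j\leq\alpha$ with $\alpha_j\in H^{-1+j\eps}$. Given $\alpha_j$, the measure $\nu_0*\alpha_j$ is non-zero and has no atom at $0$. So there is $\chi_j\in C_c^\infty(\RR\setminus\{0\})$ with $0\leq\chi_j\leq1$ such that
\[
 \alpha_{j+1}=J_*\big(\chi_j\cdot(\nu_0*\alpha_j)\big)
\]
is non-zero. This measure lies in $H^{-1+(j+1)\eps}$, and $\alpha_{j+1}\leq J_*(\nu*\alpha)=\alpha$. Once $j\eps\geq2$, the measure $\alpha_j$ has a continuous density.
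\end{proof}

An exhaustion argument now gives the general theorem.

\begin{proof}[Proof of Theorem \ref{thm:rde}]
Let $\mu$ be a solution which is not a point mass. Let $\mathcal L$ be the set of measures $\alpha\leq\mu$ that have a lower semicontinuous density $\RR\to[0,\infty]$. If $f_1,f_2,\dots$ are such densities, then $\sup_nf_n$ is lower semicontinuous and is bounded almost everywhere by the density of the absolutely continuous part of $\mu$. So it also defines an element of $\mathcal L$. It follows that $\mathcal L$ contains an element $\alpha^*$ of maximal mass, and that $\alpha^*$ dominates every element of $\mathcal L$.

We claim that $\mathcal T$ preserves $\mathcal L$. If $\alpha\in\mathcal L$ has density $f$, then $\mathcal T\alpha\leq\mathcal T\mu=\mu$, and $\nu*f$ is lower semicontinuous by Fatou's lemma. The density of $\mathcal T\alpha$ is $x^{-2}(\nu*f)(-1/x)$ for $x\neq0$. Giving it the value $0$ at $x=0$ makes it lower semicontinuous on $\RR$.

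Therefore $\mathcal T\alpha^*\leq\alpha^*$, and equality holds because the masses agree. The measure $\mu-\alpha^*$ is then invariant under $\mathcal T$ as well. If it were non-zero, Proposition \ref{prop:piece} would give a non-zero $\alpha'\leq\mu-\alpha^*$ with a continuous density. Then $\alpha^*+\alpha'\in\mathcal L$, which contradicts maximality. Hence $\mu=\alpha^*$.
\end{proof}

To apply this to $T$, we use the usual decomposition into finite and infinite subtrees. Condition $T$ on survival and let $N\geq1$ be the number of children of the root whose subtrees are infinite. Given $N$, the potential at the root and the finite subtrees with their potentials, the $N$ infinite subtrees are independent copies of $T$ conditioned on survival. Condition \eqref{eq:branch} holds because $\PP(Z\geq2)>0$ and $q>0$. We obtain Theorem \ref{thm:cond} (i).

\begin{cor}\label{cor:cond}
If $Z$ is not constant and $0<\lambda<m$, then the law of $C_\lambda$ given survival is absolutely continuous.
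\end{cor}

\begin{proof}
We work conditionally on survival and set $X=\sqrt\lambda/(\lambda+C_\lambda)$. Finite subtrees have conductance zero, so \eqref{eq:cond} reads $C_\lambda=\sum_{i=1}^N(1-\sqrt\lambda X_i)$, where the $X_i$ belong to the infinite subtrees. Consequently
\begin{equation}\label{eq:condrde}
 X=J\Big(-\frac{\lambda+N}{\sqrt\lambda}+\sum_{i=1}^NX_i\Big),
\end{equation}
and the law of $X$ is a solution with $U=-(\lambda+N)/\sqrt\lambda$.

The variable $N$ is not constant. Indeed, $N=Z$ if $q=1$, and $\PP(N=1)>0$ if $q<1$. If $C_\lambda$ were equal to a constant $a$, then $a>0$ and \eqref{eq:cond} would force $N=\lambda+a$. So $X$ is not constant, and it has a density by Theorem \ref{thm:rde}. The same is then true of $C_\lambda=\sqrt\lambda/X-\lambda$.
\end{proof}

\section{More properties of $\mu$}\label{sec:more}

In this section we prove Theorem \ref{thm:spectrum} and Theorem \ref{thm:cond} (ii). For the former we need to know where the density of $\mu$ is positive.

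For $\zeta\in\HH$, let $P_\zeta$ be the exit distribution of hyperbolic Brownian motion started at $\zeta$, that is, the Cauchy law
\[
 P_\zeta(dx)=\frac1\pi\frac{\im\zeta}{|x-\zeta|^2}\,dx.
\]
For $\zeta\in\RR$ we set $P_\zeta=\delta_\zeta$. Stability of Cauchy laws and conformal invariance give
\begin{equation}\label{eq:cauchy}
 P_\zeta*P_{\zeta'}=P_{\zeta+\zeta'},\qquad J_*P_\zeta=P_{J(\zeta)}\quad(\zeta\neq0).
\end{equation}

\begin{prop}\label{prop:lower}
Assume that the support of $(U,N)$ contains a point $(u,k)$ with $u=2\sqrt k\cos(\pi t)$ for an irrational $t$. Then every solution $\mu$ satisfies $\mu\geq aP_i$ for some $a>0$.
\end{prop}

\begin{proof}
If $\mu=\delta_x$, then $x(U+Nx)=-1$ almost surely, and therefore $kx^2+ux+1=0$. This is impossible because $u^2<4k$. So $\mu$ has a lower semicontinuous density by Theorem \ref{thm:rde}.

Let $O$ be the set of points of $\partial\HH$ that have a neighbourhood on which $\mu$ dominates a positive multiple of $P_i$. It is open, and it is non-empty by lower semicontinuity. As $\partial\HH$ is compact, it is enough to prove that $O=\partial\HH$.

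We first show that $g_wO\subseteq O$ for all $w\in\supp\nu$. Let $x\in O$, so that $\mu\geq a_1P_i$ on an open arc $I\ni x$. There are an open arc $I'\ni g_wx$ and a bounded neighbourhood $D$ of $w$ such that $g_{w'}I\supseteq I'$ for all $w'\in D$. The points $g_{w'}i$ with $w'\in D$ stay in a compact subset of $\HH$, so $(g_{w'})_*P_i=P_{g_{w'}i}\geq a_2P_i$ for some $a_2>0$. By \eqref{eq:stat},
\[
 \mu\geq\int_D(g_{w'})_*\mu\ \nu(dw')\geq a_1a_2\,\nu(D)\,P_i\qquad\text{on }I'.
\]
Since $\nu(D)>0$, we get $g_wx\in O$.

Now consider the M\"obius map $R(x)=J(u+kx)$. If $x\in O\cap\RR$, then $x\in\supp\mu$, so $w=u+(k-1)x$ belongs to $\supp\nu$ and $R(x)=g_wx\in O$. If $\infty\in O$, then $R(\infty)=0=g_w\infty\in O$ for any $w\in\supp\nu$. Thus $R(O)\subseteq O$. The matrix of $R$ in $\SL$ has trace $u/\sqrt k=2\cos(\pi t)$, so $R$ is conjugate to an irrational rotation of the circle. The backward orbit of every point therefore meets $O$, and it follows that $O=\partial\HH$.
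\end{proof}

We turn to the operator $H$ and assume $1<m<\infty$. An analytic map from $\HH$ to itself has finite and non-zero vertical boundary values at almost every real point. By Fubini's theorem there is a set $\mathcal E\subseteq\RR$ of full Lebesgue measure such that, for each $E\in\mathcal E$, all the Green functions in \eqref{eq:schur} almost surely have finite non-zero limits as $z=E+i\eta$ tends to $E$. We write $\Gamma(E)$ and $S(E)$ for the limits of $\Gamma$ and $S$. They lie in $\HH\cup\RR$ and still satisfy \eqref{eq:schur}. For $E\in\mathcal E$ we define two probability measures on $\RR$,
\[
 \mu_E=\EE\big[P_{\Gamma(E)}\ \big|\ T\text{ survives}\big],\qquad\kappa_E=\EE\big[P_{S(E)}\big].
\]
Exchanging an imaginary part for a Cauchy variable is a classical device, going back to Lloyd \cite{Llo}. The use of the recursion at real energies goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}.

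\begin{lem}\label{lem:muE}
For almost every $E\in\Sigma$ there is $a(E)>0$ such that $\mu_E\geq a(E)P_i$.
\end{lem}

\begin{proof}
Fix $E\in\mathcal E$, condition $T$ on survival and decompose it as in Section \ref{sec:density}. Let $U$ be $E-V$ plus the sum of the Green functions at $E$ of the finite subtrees of the root's children. These are values of real rational functions, so $U$ is real. Numbering the infinite subtrees by $1,\dots,N$, we have
\[
 \Gamma(E)=J(\zeta),\qquad\zeta=U+\sum_{j=1}^N\Gamma_j(E)\neq0.
\]
Given the tree and the potential, sample $X_1,\dots,X_N$ independently with laws $P_{\Gamma_j(E)}$. By \eqref{eq:cauchy}, the sum $U+\sum_jX_j$ has conditional law $P_\zeta$. It is thus almost surely non-zero, and its image under $J$ has conditional law $P_{\Gamma(E)}$. On the other hand, given only $(U,N)$, the $X_j$ are independent with law $\mu_E$. So $\mu_E$ is a solution for this pair $(U,N)$.

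Let $v\in\supp V$ and let $k\geq1$ satisfy $\PP(Z=k)>0$. With positive probability the root has $k$ children, all of their subtrees are infinite, and the potential at the root lies in a prescribed neighbourhood of $v$. Hence $(E-v,k)$ belongs to the support of $(U,N)$. Proposition \ref{prop:lower} therefore applies to all but countably many $E\in\mathcal E\cap(v-2\sqrt k,v+2\sqrt k)$. Countably many of these intervals cover $\Sigma$.
\end{proof}

The next lemma turns information at fixed energies into a lower bound on $\sigma$. It requires no uniformity in $E$.

\begin{lem}\label{lem:fatou}
We have $\sigma(dE)\geq f(E)\,dE$, where
\[
 f(E)=\liminf_{n\to\infty}f_{1/n}(E),\qquad f_r(E)=\frac1\pi\int\frac{r}{x^2+r^2}\,\kappa_E(dx).
\]
\end{lem}

\begin{proof}
Fix the tree and the potential, and let $G_r(z)=J(S(z)+ir)$ for $r>0$. This is an analytic map from $\HH$ to itself, and $-iy\,G_r(iy)\to1$ as $y\to\infty$. It is therefore the Stieltjes transform of a probability measure $\rho_r$. Since $|G_r|\leq1/r$, this measure is absolutely continuous, and by \eqref{eq:cauchy} its density is
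\[
 \frac1\pi\im J\big(S(E)+ir\big)=\frac1\pi\frac{\im S(E)+r}{|S(E)+ir|^2}=\frac1\pi\int\frac{r}{x^2+r^2}\,P_{S(E)}(dx).
\]
Taking expectations, $\EE[\rho_r]$ has density $f_r$.

As $r\to0$ we have $G_r\to G$ pointwise on $\HH$, so $\rho_r$ converges weakly to the spectral measure of $H$ at the root. Let $\psi\geq0$ be continuous with compact support. By bounded convergence and Fatou's lemma,
\[
 \int\psi\,d\sigma=\lim_{n\to\infty}\int\psi(E)f_{1/n}(E)\,dE\geq\int\psi(E)f(E)\,dE.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
We start with (ii). Let $E\in\mathcal E$ be an energy for which the conclusion of Lemma \ref{lem:muE} holds. On the event $\{Z_o\geq1\}$ we write $S(E)=S'+\Gamma_1(E)$, where $S'\in\HH\cup\RR$ is independent of the first subtree. Let $\tau=\EE[P_{S'}\II_{\{Z_o\geq1\}}]$, which is a non-zero finite measure on $\RR$. Keeping only the event that the first subtree is infinite, we get
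\[
 \kappa_E\geq q\,\tau*\mu_E\geq q\,a(E)\,\tau*P_i.
\]
The measure on the right has a bounded, continuous and strictly positive density. The value of this density at $0$ is a lower bound for $f(E)$. Hence $f>0$ almost everywhere on $\Sigma$, and (ii) follows from Lemma \ref{lem:fatou}.

For (i), let $V=0$ and let $Z$ and $Z_o$ be Poisson with mean $c$. If $c>1$, then $\Sigma=\RR$ and (ii) applies. If $c\leq1$, the limiting tree is almost surely finite. Then $\sigma_c$ is carried by the countable set of eigenvalues of finite trees.
\end{proof}

It remains to prove smoothness for the conductance. When $Z$ has all moments, no particles need to be discarded, and the gain of regularity from Proposition \ref{prop:piece} can be applied to the whole measure.

\begin{proof}[Proof of Theorem \ref{thm:cond} (ii)]
Let $\varrho$ be the law of $\gamma$ given survival, a measure on $[0,1]$, and let $p_k=\PP(N=k)$. Assume first that $Z$, and hence $N$, has finite moments of all orders.

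By the proof of Corollary \ref{cor:cond}, the law of $X=1-\gamma$ is a solution of \eqref{eq:condrde} with $\lambda=1$, and it has no atoms. The corresponding step $W_1$ is not constant and satisfies $|W_1|\leq2N$. We apply Lemma \ref{lem:decay} to \eqref{eq:stat}, with $\chi=1$ on $[0,1]$, and obtain
\begin{equation}\label{eq:rhodecay}
 |\widehat\varrho(\xi)|\leq C(1+|\xi|)^{-\eps}.
\end{equation}

Let $F_n(x)=x/(1+nx)$, which is the $n$-th iterate of $F_1$. Equation \eqref{eq:cond} says that $\varrho=\sum_{k\geq1}p_k(F_1)_*(\varrho^{*k})$. We substitute this identity repeatedly into its own term $k=1$. Since $p_1<1$, this yields
\begin{equation}\label{eq:series}
 \varrho=\sum_{n\geq1}\sum_{k\geq2}p_1^{n-1}p_k\,(F_n)_*(\varrho^{*k}),
\end{equation}
with the convention $0^0=1$.

We claim that for every $s\in\RR$ there is $B=B(s)$ such that every finite measure $\alpha$ on $[0,k]$ satisfies
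\begin{equation}\label{eq:poly}
 \|(F_n)_*\alpha\|_{H^s}\leq B\,(nk)^B\,\|\alpha\|_{H^s}.
\end{equation}
To see this, choose a smooth $\chi$ which equals $1$ on $[0,k]$, is supported in $I=[-1/(2n),k+1]$, and satisfies $|\chi^{(j)}|\leq C_jn^j$ for all $j$. On $I$ we have $1/2\leq1+nx\leq3nk$. So each derivative of $F_n$ on $I$, and of $F_n^{-1}$ on $F_n(I)$, is bounded by a polynomial in $nk$. By the chain rule, the operator $\alpha\mapsto(F_n)_*(\chi\alpha)$ and its adjoint $\psi\mapsto\chi\cdot(\psi\circ F_n)$ have polynomially bounded norms on $H^j$ for every integer $j\geq0$. Duality covers the negative integers, and interpolation gives \eqref{eq:poly}.

Suppose now that $\varrho\in H^s$. For $k\geq2$ we have $|\widehat\varrho|^k\leq|\widehat\varrho|^2$, so \eqref{eq:rhodecay} gives $\|\varrho^{*k}\|_{H^{s+\eps}}\leq C\|\varrho\|_{H^s}$ uniformly in $k$. By \eqref{eq:series} and \eqref{eq:poly}, with $B=B(s+\eps)$,
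\[
 \|\varrho\|_{H^{s+\eps}}\leq CB\,\|\varrho\|_{H^s}\sum_{n\geq1}p_1^{n-1}n^B\sum_{k\geq2}p_kk^B<\infty.
\]
Starting from $s=-1$, we find that $\varrho$ belongs to every $H^s$, and so it has a $C^\infty$ density. The law of $C_1$ given survival is $\sum_kp_k\varrho^{*k}$. Its Fourier transform is bounded in modulus by $|\widehat\varrho|$, so it has a $C^\infty$ density too.

Conversely, assume that $\varrho$ has a $C^\infty$ density on $\RR$. This density vanishes to infinite order at $1$, so $\PP(C_1>t)=q\,\varrho((t/(1+t),1])$ decays faster than every power of $t$. Without conditioning, $C_1$ is a sum of $Z$ independent copies of $\gamma$, and $\EE[\gamma]>0$. Jensen's inequality, applied given $Z$, shows that $\EE[\gamma]^j\,\EE[Z^j]\leq\EE[C_1^j]<\infty$ for every $j\geq1$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{quest}
Does $\sigma_c$ have a singular continuous part for some $c>1$? Our proof discards a Lebesgue null set of energies, and such a part would be carried by a null set. A negative answer would complete the Lebesgue decomposition of $\sigma_c$.
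\end{quest}

\begin{quest}
For the Anderson model with a Bernoulli potential on a regular tree of degree at least three, does $\sigma$ have a bounded density? One approach would be to make Proposition \ref{prop:typical} uniform in the energy, and to bound the density contributed by the atypical particles.
\end{quest}

\begin{quest}
How smooth is the density of $C_\lambda$ for $\lambda\neq1$? The proof of Theorem \ref{thm:cond} (ii) uses that a path of $n$ vertices without branching distorts lengths only polynomially in $n$. For $\lambda\neq1$ the distortion is exponential, and we expect only a finite degree of smoothness when $p_1>0$.
\end{quest}

\begin{quest}
Bordenave, Sen and Vir\'ag \cite{BSV} also found a continuous part in the density of states of supercritical bond percolation on $\ZZ^2$. Is there an absolutely continuous part? Our argument needs independent subtrees hanging off a path, and it does not apply on a lattice.
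\end{quest}

\end{document}
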